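\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Global solutions for stochastic hydrostatic Euler equations]
{Global Pathwise Solutions for Hydrostatic Euler Equations with Arbitrarily Weak Transport Noise}
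\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The hydrostatic Euler equations are ill-posed in Sobolev spaces, and their smooth solutions can blow up in finite time. We show that a rough transport noise of Kraichnan type makes the two-dimensional equations in a channel globally well-posed. Every initial datum with bounded vorticity generates a unique pathwise solution, which exists for all time with probability one. No Rayleigh condition, analyticity or smallness is imposed on the datum, and the noise may be arbitrarily weak and confined to arbitrarily small scales. Every solution converges exponentially fast to a Couette flow. For data satisfying the local Rayleigh condition, we recover the deterministic solution in the zero-noise limit, with an error of the order of the noise amplitude.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\R/2\pi\Z$ and $\D=\T\times(0,\pi)$. The two-dimensional hydrostatic Euler equations, or inviscid primitive equations (PEs), in the channel $\D$ read
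\begin{equation}\label{HE}
\p_tu+u\p_xu+w\p_zu+\p_xp=0,\quad \p_zp=0,\quad \p_xu+\p_zw=0,\quad w|_{z=0,\pi}=0 .
\end{equation}
The dimensions of the channel can be changed by scaling, and a Galilean transformation gives $\int_0^\pi u\,dz=0$. The vorticity $\omega=\p_zu$ is then transported by the velocity
\begin{equation}\label{BS}
v[\omega]=(u,w)=(\p_z\psi,-\p_x\psi),\qquad \p_z^2\psi=\omega,\qquad \psi|_{z=0,\pi}=0 .
\end{equation}
Note that $w$ has one horizontal derivative \emph{less} than $\omega$.

We add to the transporting velocity a small random incompressible field which is white in time:
\begin{equation}\label{SHE}
d\omega+v[\omega]\cdot\nabla\omega\,dt+\eps\sum_{n}\sigma_n\cdot\nabla\omega\circ dW^n=0,\qquad \omega(0)=\omega_0 .
\end{equation}
Here $\nabla=(\p_x,\p_z)$, $\eps>0$, and the $W^n$ are independent Brownian motions. The index $n=(k,l)$ runs over $k\in\Z$, $l\ge1$ with $|n|\ge N$, and
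\begin{equation}\label{noise}
\sigma_n=(\sigma_n^x,\sigma_n^z)=|n|^{-2-\alpha}\big(l\,e_k(x)\cos lz,\ -e_k'(x)\sin lz\big),
\end{equation}
where $e_0=1$, and $e_k=\sqrt2\cos kx$, $e_{-k}=\sqrt2\sin kx$ for $k\ge1$. This is Kraichnan's noise \cite{Kra}, adapted to impermeable walls. It is H\"older continuous in space with every exponent below $\alpha$, and it involves only wave numbers of size at least $N$.

Equation \eqref{SHE} is the hydrostatic case of Holm's stochastic advection by Lie transport \cite{Holm}. In terms of the velocity it reads, formally,
\begin{gather*}
du+(u\p_xu+w\p_zu)\,dt+\eps\sum_n\sigma_n^z\p_zu\circ dW^n+\p_x\,dP=0,\\
\p_z\,dP=\eps\sum_n\sigma_n^x\p_zu\circ dW^n,
\end{gather*}
where the mean of the periodic function $\p_xP$ keeps the total flux equal to zero.

\medskip
{\noindent\bf Main Results.} Solutions are defined in Definition \ref{def:sol}. Integrals over $\D$ are normalized to be averages, $\bar\omega_0$ is the mean of $\omega_0$, and $\|\cdot\|_r$ is the norm of $L^2_xH^r_z$ (see Section \ref{sec:spaces}).

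\begin{theorem}\label{thm:main}
There is an absolute constant $\alpha_0\in(0,\frac18]$ such that the following holds for all $\alpha\in(0,\alpha_0]$, $N\ge1$ and $\eps>0$. Let a stochastic basis carrying the Brownian motions $W^n$ be given, and let $\omega_0$ be $\mathcal F_0$-measurable with $\|\omega_0\|_{L^\infty}<\infty$ a.s.
\begin{enumerate}
\item[(i)] Equation \eqref{SHE} has a unique global pathwise solution. Almost surely, $\|\omega(t)\|_{L^\infty}\le\|\omega_0\|_{L^\infty}$ for all $t\ge0$, and $\p_xu,\,w\in L^2((0,\infty)\times\D)$.
\item[(ii)] Suppose that the data $\omega_0^i$ have a common deterministic $L^\infty$ bound and that $\|\omega_0^i-\omega_0\|_{-1/4}\to0$ in probability. Then $\sup_{t\le T}\|\omega^i-\omega\|_{-1/4}\to0$ in probability for every $T$.
\item[(iii)] If $\|\omega_0\|_{L^\infty}\le M$ a.s., there is $\gamma=\gamma(M,\eps,\alpha,N)>0$ such that
\begin{equation}\label{decay}
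\E\sup_{t\ge0}e^{\gamma t}\|\omega(t)-\bar\omega_0\|_{L^2}^2\le2M^2,\qquad
\E\int_0^\infty e^{\gamma t}\|\nabla\omega\|_{-1/4}^2\,dt\le\frac{M^2}{2\gamma}.
\end{equation}
In particular, $u$ converges a.s.\ to the Couette flow $\bar\omega_0(z-\frac\pi2)$ at an exponential rate.
\end{enumerate}
\end{theorem}

The second result shows that these solutions follow the classical convex solutions of \eqref{HE} for as long as the latter exist.

\begin{theorem}\label{thm:limit}
Let $\alpha$ and $N$ be as in Theorem \ref{thm:main}. Let $\omega^*\in C^2([0,T]\times\overline\D)$ solve \eqref{SHE} with $\eps=0$ and satisfy the local Rayleigh condition $\p_z\omega^*\ge\kappa>0$. Let $\omega^\eps$ be the solution of \eqref{SHE} with datum $\omega^*(0)$. Then
\[
\E\sup_{t\le T}\|\omega^\eps(t)-\omega^*(t)\|_{L^2}^2\le C\eps^2,
\]
with $C$ independent of $\eps$.
\end{theorem}

{\noindent\bf Related literature.}
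System \eqref{HE} is ill-posed in Sobolev spaces \cite{Ren,HKN,ILT}. It is locally well-posed for analytic data \cite{KTVZ} and under the local Rayleigh condition \cite{Bre99,MW}. Smooth solutions can blow up \cite{CINT,Wong}, and convex solutions can cease to be smooth and convex in finite time \cite{Can}. Convex integration produces weak solutions, but they are not unique \cite{CM,BMT}. Global well-posedness for large data is known in the presence of dissipation. See \cite{CT} for the viscous PEs, \cite{LLTW} for the uniqueness of their weak solutions in two dimensions, and \cite{LT} for two-dimensional flows with horizontal dissipation of order greater than one.

For the stochastic equations with Lipschitz multiplicative noise, Hu and Lin obtained local martingale solutions for analytic data \cite{HL1}. In \cite{HL2}, which is the starting point of this paper, they constructed local pathwise solutions for vorticity in $H^s$, $s\ge6$, under the local Rayleigh condition. In both works the noise is a perturbation, and the deterministic restrictions on the data remain. The regularizing effect of random damping and random diffusion was studied in Gevrey classes in \cite{HLL}.

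Transport noise restores uniqueness for linear transport equations \cite{FGP}, and a sufficiently strong one delays blow-up with high probability in several viscous models \cite{FL,FGL}. The work closest to our method is that of Coghi and Maurelli \cite{CoM} on the 2D Euler equations. They discovered that rough Kraichnan noise produces a coercive term in the evolution of a negative Sobolev norm, and they deduced pathwise uniqueness from it. We take this idea from them. It has been developed for passive scalars in \cite{GGM}, and for the Euler, generalized SQG and related equations in \cite{BGM,GLP,LuoTang}. In those fluid models the velocity is at least as regular as the transported scalar, which is not the case in \eqref{BS}.

\medskip
{\noindent\bf Main contribution.}
1. To our knowledge, Theorem \ref{thm:main} is the first almost sure global well-posedness result for the inviscid PEs with arbitrary data and arbitrarily weak noise. Compared with \cite{HL2}, it removes the Rayleigh condition, lowers the regularity of the vorticity from $H^6$ to $L^\infty$, and replaces local by global existence. The noise is responsible for this, and it does not belong to the Lipschitz class of \cite{HL2}.

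2. We use a norm which is negative in the vertical variable only. In such a norm the noise controls a \emph{full} horizontal derivative, and the price of its regularity $\alpha$ is paid in the vertical direction alone (Lemma \ref{lem:ito}). This matches \eqref{BS}, which loses one derivative in $x$ and gains two in $z$. The estimate holds up to the walls, where the noise is inhomogeneous and its normal component vanishes.

3. We flatten the norm at low vertical frequencies. The nonlinearity then becomes a small commutator, whatever the sizes of $M$ and $\eps$. This gives bounds that are uniform in time, together with the decay \eqref{decay}.

\medskip
Section \ref{sec:prelim} contains the coercivity estimate, and Section \ref{sec:notion} defines solutions. Existence and uniqueness are treated in Sections \ref{sec:mart} and \ref{sec:unique}. The two theorems are proved in Sections \ref{sec:proof1} and \ref{sec:proof2}.

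\section{Preliminaries}\label{sec:prelim}

We write $a\lesssim b$ for $a\le Cb$. Unless stated otherwise, $C$ may depend on $\alpha$ and $N$, but not on $\eps$, $M$, or the parameters $L$ and $\nu$ introduced below.

\subsection{Function spaces and stochastic setting}\label{sec:spaces}
We extend $\omega$ and $u$ evenly in $z$, and $\psi$ and $w$ oddly, so that all functions are defined on $\T^2$. The fields $\sigma_n$ have the same parity as $v$. For a function $g(z)=\sum_j\hat g_je^{ijz}$ we set
\[
|g|_r^2=\sum_{j\in\Z}\la j\ra^{2r}|\hat g_j|^2,\qquad A(g)=\sum_{j\in\Z}\la j\ra|\hat g_j|,\qquad \la j\ra=(1+j^2)^{1/2}.
\]
The space $X^r=L^2(\T_x;H^r(\T_z))$ has the norm $\|f\|_r^2=\int|f(x,\cdot)|_r^2\,dx$. We write $(\cdot,\cdot)$ for the $L^2$ pairing in $z$, and $\la\cdot,\cdot\ra$ for the pairing in $(x,z)$. All measures are normalized. We use two classical facts on $\T=(-\pi,\pi]$:
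\begin{equation}\label{mult}
|gh|_r\lesssim|g|_\rho|h|_r\quad(\rho>\tfrac12,\ |r|\le\rho),\qquad
|\sgn(z)h|_r\lesssim|h|_r\quad(|r|<\tfrac12).
\end{equation}
For $L\ge1$, let $K_{s,L}$ be the Fourier multiplier in $z$ with symbol $(1+j^2/L^2)^{-s}$.

A stochastic basis $(\Omega,\mathcal F,(\mathcal F_t),\Pb)$ is assumed to satisfy the usual conditions, and $W=(W^n)$ is a family of independent $(\mathcal F_t)$-Brownian motions. Random initial data are measurable as $L^2$-valued maps.

We use the It\^o formula of \cite{KR,Par} for a Gelfand triple $V\subset H\subset V'$ of separable Hilbert spaces. Suppose that $df=F\,dt+\sum_nG_n\,dW^n$ in $V'$, that $f(0)\in H$, and that $\|f\|_V^2+\|F\|_{V'}^2+\sum_n\|G_n\|_H^2$ is a.s.\ locally integrable in time. Then $f$ is continuous in $H$, and
\begin{equation}\label{KR}
d\|f\|_H^2=\Big(2\la F,f\ra_{V',V}+\sum_n\|G_n\|_H^2\Big)dt+2\sum_n(G_n,f)_H\,dW^n .
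\end{equation}

\subsection{The noise}
From now on $0<\alpha\le\frac18$. Clearly $\sum_n\|\sigma_n\|_{L^\infty}^2<\infty$. For $k\ge1$ we have $e_k^2+e_{-k}^2=2$, $(e_k')^2+(e_{-k}')^2=2k^2$ and $e_ke_k'+e_{-k}e_{-k}'=0$. Hence, on each vertical line,
\begin{equation}\label{cov}
\sum_n\sigma_n(x,z)\otimes\sigma_n(x,z')=\sum_{l\ge1}
\begin{pmatrix}a_l\cos lz\cos lz'&0\\0&b_l\sin lz\sin lz'\end{pmatrix},
\end{equation}
where $a_l=\sum_kl^2|n|^{-4-2\alpha}$ and $b_l=\sum_kk^2|n|^{-4-2\alpha}$, both sums being over $|n|\ge N$. Each of these two sequences satisfies
\begin{equation}\label{cl}
0\le c_l\le5\,l^{-1-2\alpha}\quad(l\ge1),\qquad c_l\ge\tfrac1{125}\,l^{-1-2\alpha}\quad(l\ge N).
\end{equation}
The upper bound follows from $\sum_k(k^2+l^2)^{-1}\le5/l$. The lower bound follows by keeping the terms with $l\le|k|\le2l$.

Let $q(z)=\operatorname{diag}(q_1,q_2)$ be the matrix \eqref{cov} at $z'=z$. By \eqref{cl}, its series converges in $H^{1/2+\alpha}(\T)$. By \eqref{mult}, multiplication by $q$ is therefore bounded on $X^r$ for $|r|\le\frac12$. As usual for Kraichnan noise, \eqref{SHE} is understood in its It\^o form
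\begin{equation}\label{Ito}
d\omega+\dv(v[\omega]\omega)\,dt+\eps\sum_n\sigma_n\cdot\nabla\omega\,dW^n=\frac{\eps^2}2\dv(q\nabla\omega)\,dt .
\end{equation}
The last term gives no dissipation in $L^2$, since it is cancelled exactly by the quadratic variation.

\subsection{Preliminary estimates}

\begin{lemma}\label{lem:BS}
Let $f\in X^0$ be even in $z$, with $\p_xf\in X^{-3/8}$. Then $(u,w)=v[f]$ is divergence free on $\T^2$, and for a.e.\ $x$,
\[
\sup_z|u|+|u|_1\lesssim|f|_0,\qquad A(w)\lesssim|\p_xf|_{-3/8}.
\]
\end{lemma}

\begin{proof}
The odd function $\psi$ satisfies $\p_z^2\psi=\sgn(z)f$ on $\T$, which gives the first bound. By \eqref{mult}, $|w|_{13/8}\lesssim|\p_xf|_{-3/8}$. Finally $A(w)\lesssim|w|_{13/8}$, because $\frac{13}8>\frac32$.
\end{proof}

Let $\mathcal T$ be a multiplier in $z$ with symbol $i\,m(j)$, where $m$ is real and odd. It is skew-adjoint, so $2(wf,\mathcal Tf)=([w,\mathcal T]f,f)$ for real $w$ and $f$. Consequently
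\begin{equation}\label{comm}
|(wf,\mathcal Tf)|\le\frac12\sum_{j,j'}|m(j)-m(j')|\,|\hat w_{j-j'}|\,|\hat f_j|\,|\hat f_{j'}|
\end{equation}
whenever $A(w)<\infty$ and $f,\mathcal Tf\in L^2(\T)$.

The next lemma is the key estimate. It determines $\alpha_0$.

\begin{lemma}\label{lem:coer}
There is an absolute constant $\alpha_0\in(0,\frac18]$ with the following property. Let $\alpha\le\alpha_0$, $s\in[\frac18,\frac14]$, $L\ge N$ and $K=K_{s,L}$. Let $(c_l)$ satisfy \eqref{cl}, and let either $\phi_l=\cos lz$ for all $l$, or $\phi_l=\sin lz$ for all $l$. Then, for every real $g\in H^{-s}(\T)$,
\begin{gather}
\sum_lc_l\,(K(\phi_lg),\phi_lg)\le\Big(\sum_lc_l\Big)(Kg,g),\label{HS}\\
\sum_lc_l\big[(\phi_l^2g,Kg)-(K(\phi_lg),\phi_lg)\big]\ge L^{-2\alpha}|g|_{-s-\alpha}^2 .\label{coer}
\end{gather}
\end{lemma}

\begin{proof}
All constants in this proof are absolute. It suffices to treat trigonometric polynomials. Indeed, \eqref{HS} and the multiplier property of $\sum_lc_l\phi_l^2$ make both sides of \eqref{coer} continuous on $H^{-s}$. Set
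\[
\lambda_j=(L^2+j^2)^{1/2},\qquad \beta_j=\lambda_j^{-2s},\qquad \delta_l(j)=2\beta_j-\beta_{j+l}-\beta_{j-l}.
\]
The symbol of $K$ is $L^{2s}\beta_j$. The sequence $\lambda_j$ is even and $1$-Lipschitz, and $\lambda_j\ge\max(1,|j|)$. With upper signs for cosines and lower signs for sines,
\begin{align*}
L^{-2s}(K(\phi_lg),\phi_lg)&=\frac14\sum_j(\beta_{j+l}+\beta_{j-l})|\hat g_j|^2\pm\frac12\sum_j\beta_j\operatorname{Re}\big(\hat g_{j-l}\overline{\hat g_{j+l}}\big),\\
L^{-2s}(\phi_l^2g,Kg)&=\frac12\sum_j\beta_j|\hat g_j|^2\pm\frac14\sum_j(\beta_{j+l}+\beta_{j-l})\operatorname{Re}\big(\hat g_{j-l}\overline{\hat g_{j+l}}\big).
\end{align*}
Thus the left side of \eqref{coer} equals
\begin{equation}\label{form}
\frac{L^{2s}}4\Big[\sum_jd_j|\hat g_j|^2\mp\sum_{j,l}c_l\delta_l(j)\operatorname{Re}\big(\hat g_{j-l}\overline{\hat g_{j+l}}\big)\Big],\qquad d_j=\sum_lc_l\delta_l(j).
\end{equation}
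The second sum is the effect of the walls.

\medskip
\noindent\underline{\textbf{The diagonal part:}} By Taylor's formula,
\begin{equation}\label{taylor}
|\delta_l(j)|\lesssim l^2\lambda_j^{-2s-2}\qquad\text{for }l\le\lambda_j/2 .
\end{equation}
These $l$ contribute $O(\lambda_j^{-2s-2\alpha})$ to $d_j$. The contribution of $\lambda_j/2<l\le17\lambda_j$ is at least
\[
-C\lambda_j^{-1-2\alpha}\sum_{|i|\le18\lambda_j}\lambda_i^{-2s}\ge-C\lambda_j^{-2s-2\alpha},
\]
since $2s\le\frac12$. If $l>17\lambda_j$, then $l\ge N$ and $\lambda_{j\pm l}\ge16\lambda_j$. As $2s\ge\frac14$, this gives $\beta_{j\pm l}\le\beta_j/2$ and $\delta_l(j)\ge\beta_j$. Moreover, $\sum_{l>17\lambda_j}l^{-1-2\alpha}\ge(18\lambda_j)^{-2\alpha}/(2\alpha)$. Therefore
\begin{equation}\label{diag}
d_j\ge\Big(\frac c\alpha-C\Big)\lambda_j^{-2s-2\alpha},\qquad c>0 .
\end{equation}

\medskip
\noindent\underline{\textbf{The off-diagonal part:}} Write $i=j-l$, $i'=j+l$ and $h_i=\lambda_i^{-s-\alpha}|\hat g_i|$. Define a symmetric matrix by
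\[
B(i,i')=B(i',i)=c_l|\delta_l(j)|(\lambda_i\lambda_{i'})^{s+\alpha},
\]
with all other entries zero. The second sum in \eqref{form} is bounded in modulus by $\sum B(i,i')h_ih_{i'}$. Let $\Lambda$ and $\mu$ be the larger and the smaller of $\lambda_i,\lambda_{i'}$.

If $l\le\lambda_j/2$, then $\Lambda\le\frac32\lambda_j$, and \eqref{taylor} gives $B\lesssim\Lambda^{-1}$. If $l>\lambda_j/2$, then $\Lambda\le3l$. Hence $c_l\lesssim\Lambda^{-1-2\alpha}$, and $|\delta_l(j)|\le2\mu^{-2s}+2\lambda_j^{-2s}$ gives
\[
B\lesssim\Lambda^{-1}\big[(\Lambda/\mu)^s+(\Lambda/\lambda_j)^{2s}\big].
\]
The last ratio is bounded unless $\lambda_j<\Lambda/4$, and in that case $\mu\ge\Lambda-|i+i'|\ge\Lambda/2$. In all cases,
\[
B(i,i')\lesssim\Lambda^{-3/4}\mu^{-1/4}+\mathbf 1_{\{\lambda_j<\Lambda/4\}}\Lambda^{-1/2}\lambda_j^{-1/2}.
\]
It follows that, for fixed $i$,
\begin{align*}
\sum_{i'}B(i,i')\lambda_{i'}^{-1/2}&\lesssim\lambda_i^{-3/4}\sum_{\lambda_{i'}\le\lambda_i}\lambda_{i'}^{-3/4}+\lambda_i^{-1/4}\sum_{\lambda_{i'}>\lambda_i}\lambda_{i'}^{-5/4}+\lambda_i^{-1}\sum_{|j|\le\lambda_i}\lambda_j^{-1/2}\\
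&\lesssim\lambda_i^{-1/2}.
\end{align*}
By Schur's test, $\sum B(i,i')h_ih_{i'}\le C\sum_ih_i^2$.

\medskip
\noindent\underline{\textbf{Combining the estimates:}} If $\alpha_0$ is small enough, \eqref{diag} shows that $d_j\ge0$ and that \eqref{form} is at least $L^{2s}\sum_jh_j^2$. This gives \eqref{coer}, because $\lambda_j\le L\la j\ra$. Finally,
\[
(K(\phi_lg),\phi_lg)\le\frac{L^{2s}}2\sum_j(\beta_{j+l}+\beta_{j-l})|\hat g_j|^2,
\]
so \eqref{HS} follows from $d_j\ge0$.
\end{proof}

We assume $\alpha\le\alpha_0$ in the rest of the paper.

\begin{lemma}\label{lem:ito}
Let $s\in[\frac18,\frac14]$, $L\ge N$ and $K=K_{s,L}$. Let $f$ and $F$ be progressively measurable, with $f(0)\in X^{-s}$ and $f,\nabla f,F\in L^2_{\rm loc}([0,\infty);X^{-s})$ a.s. Suppose that, in the sense of distributions,
\[
df+\dv F\,dt+\eps\sum_n\sigma_n\cdot\nabla f\,dW^n=\frac{\eps^2}2\dv(q\nabla f)\,dt .
\]
Then $f$ is a.s.\ continuous in $X^{-s}$, and there is a continuous local martingale $\mathcal M$ such that
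\[
d\la Kf,f\ra+\eps^2L^{-2\alpha}\|\nabla f\|_{-s-\alpha}^2\,dt\le2\la F,K\nabla f\ra\,dt+d\mathcal M .
\]
\end{lemma}

\begin{proof}
Let $H=X^{-s}$, with the inner product $\la K\cdot,\cdot\ra$, and let $V=\{f\in H:\nabla f\in H\}$. Since $K$ acts only in $z$, formula \eqref{cov} gives
\[
\sum_n\|\sigma_n\cdot\nabla f\|_H^2=\sum_l\Big(a_l\|\cos(lz)\,\p_xf\|_H^2+b_l\|\sin(lz)\,\p_zf\|_H^2\Big).
\]
By \eqref{HS}, this is at most $C\|f\|_V^2$. Both drift terms are locally square integrable in $V'$, so \eqref{KR} applies. The drift of $\la Kf,f\ra$ is
\[
2\la F,K\nabla f\ra-\eps^2\Big[\la q\nabla f,K\nabla f\ra-\sum_n\|\sigma_n\cdot\nabla f\|_H^2\Big].
\]
For each $x$, apply \eqref{coer} to $\p_xf$ with $(a_l,\cos lz)$ and to $\p_zf$ with $(b_l,\sin lz)$. Integration in $x$ completes the proof.
\end{proof}

\section{Notion of Solutions}\label{sec:notion}

\begin{definition}\label{def:sol}
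Let a stochastic basis, $W$ and $\omega_0$ be given. A \emph{global pathwise solution} of \eqref{SHE} is an adapted process $\omega$, even in $z$, with the following properties. Almost surely, for every $T>0$,
\[
\omega\in C([0,T];X^{-1/4})\cap L^\infty((0,T)\times\T^2),\qquad\nabla\omega\in L^2(0,T;X^{-1/4}).
\]
For every $\varphi\in C^\infty(\T^2)$, almost surely, for all $t\ge0$,
\begin{equation}\label{weak}
\la\omega(t)-\omega_0,\varphi\ra=\int_0^t\Big\la v[\omega]\omega-\frac{\eps^2}2q\nabla\omega,\nabla\varphi\Big\ra dt'+\eps\sum_n\int_0^t\la\sigma_n\omega,\nabla\varphi\ra\,dW^n .
\end{equation}
If the basis and $W$ are part of the unknown, and only the law of $\omega_0$ is prescribed, we speak of a \emph{global martingale solution}.
\end{definition}

\begin{remark}
By Lemma \ref{lem:BS}, the product $v[\omega]\omega$ is a function in $L^2((0,T)\times\T^2)$. By density, \eqref{weak} also holds for the even extension of any $\varphi\in C^\infty(\overline\D)$. Thus no vorticity crosses the walls, and the mean of $\omega$ is conserved.
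\end{remark}

\section{Martingale Solutions}\label{sec:mart}

In this section $\|\omega_0\|_{L^\infty}\le M$ a.s., for a constant $M$.

\subsection{The approximation scheme}
For $\nu\in(0,1]$, let $J_\nu=e^{\nu\p_x^2}$ and consider
\begin{equation}\label{app}
d\omega+\dv\big(v[J_\nu\omega]\,\omega-\nu\nabla\omega\big)\,dt+\eps\sum_n\sigma_n\cdot\nabla\omega\,dW^n=\frac{\eps^2}2\dv(q\nabla\omega)\,dt .
\end{equation}

\begin{proposition}\label{prop:app}
Equation \eqref{app} has an adapted solution $\omega^\nu$ with datum $\omega_0$, even in $z$, with paths in $C([0,\infty);L^2)\cap L^2_{\rm loc}([0,\infty);H^1)$. Almost surely, its mean is $\bar\omega_0$, the norm $\|\omega^\nu(t)-\bar\omega_0\|_0$ is nonincreasing, and $\|\omega^\nu(t)\|_{L^\infty}\le\|\omega_0\|_{L^\infty}$.
\end{proposition}

\begin{proof}
First replace $v[J_\nu\omega]$ by a given bounded, progressively measurable, divergence-free field $\tilde v$ with the same parity. The resulting linear equation is coercive in $H^1\subset L^2\subset H^{-1}$, because $\sum_n\|\sigma_n\cdot\nabla\omega\|_0^2=\la q\nabla\omega,\nabla\omega\ra$. It therefore has a unique variational solution \cite{KR,Par}, which is even in $z$ and has constant mean.

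We also need It\^o's formula for integral functionals of this solution. Let $\eta(t,x,z,a)$ be $C^1$ in $t$, Lipschitz in $(x,z)$ and $C^2$ in $a$, with $\p_a\eta$ Lipschitz in all variables. Then
\begin{equation}\label{ito-eta}
\begin{split}
d\int\eta={}&\int\Big[\p_t\eta+\tilde v\cdot\nabla\eta-\nu\,\p_a^2\eta\,|\nabla\omega|^2-\Big(\nu+\frac{\eps^2}2q\Big)\nabla\omega\cdot\nabla\p_a\eta\Big]\,dt\\
&+\eps\sum_n\Big(\int\sigma_n\cdot\nabla\eta\Big)dW^n .
\end{split}
\end{equation}
Here the derivatives of $\eta$ are taken at fixed $a$ and then evaluated at $a=\omega$. As in \cite[Appendix A]{DHV}, one obtains this by mollifying in space, applying the scalar It\^o formula and passing to the limit. The two terms containing $\p_a^2\eta\,q\nabla\omega\cdot\nabla\omega$ cancel, and we have used $\dv\tilde v=\dv\sigma_n=0$.

In particular, $\int\eta(\omega)$ is nonincreasing when $\eta=\eta(a)$ is convex. The choice $\eta=a^2$ gives the monotonicity of the $L^2$ norm. Functions $\eta\ge0$ vanishing exactly on $[-R,R]$, with $R$ rational, give the $L^\infty$ bound.

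Now let $\omega^{(0)}=\omega_0$, and let $\omega^{(i+1)}$ solve the linear equation with $\tilde v=v[J_\nu\omega^{(i)}]$. This field is bounded, since $\|v[J_\nu g]\|_{L^\infty}\le C_\nu\|g\|_0$. The noise drops out of the $L^2$ balance for $f_i=\omega^{(i+1)}-\omega^{(i)}$, which reads
\[
\frac d{dt}\|f_i\|_0^2+2\nu\|\nabla f_i\|_0^2=2\big\la v[J_\nu f_{i-1}]\,\omega^{(i)},\nabla f_i\big\ra\le\nu\|\nabla f_i\|_0^2+C_\nu M^2\|f_{i-1}\|_0^2 .
\]
Hence the iteration converges in $C([0,T];L^2)\cap L^2(0,T;H^1)$, uniformly on $\Omega$, for every $T$. The limit has the stated properties.
\end{proof}

\subsection{Uniform estimates}

\begin{proposition}\label{prop:unif}
There is $\gamma=\gamma(M,\eps,\alpha,N)>0$ such that $\omega^\nu$ satisfies \eqref{decay} for every $\nu\in(0,1]$.
\end{proposition}

\begin{proof}
Let $f=\omega^\nu-\bar\omega_0$ and $v=(u,w)=v[J_\nu\omega^\nu]$. Since $f$ has mean zero, its Fourier series shows that
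\begin{equation}\label{poinc}
\|f\|_0^2\le2\|\nabla f\|_{-1/4}^2,\qquad\|f\|_{3/4}\lesssim\|\nabla f\|_{-1/4}.
\end{equation}
Let $K=K_{1/4-\alpha,L}$, with $L\ge N$ to be chosen. Lemma \ref{lem:ito} with $F=vf-\nu\nabla f$ gives
\[
d\la Kf,f\ra+\eps^2L^{-2\alpha}\|\nabla f\|_{-1/4}^2\,dt\le2\la vf,K\nabla f\ra\,dt+d\mathcal M .
\]
Since $\la vf,\nabla f\ra=0$, we may replace $K$ on the right side by $K-1$. The symbol $\chi$ of $K-1$ satisfies
\[
|\chi(\xi)|+|\xi\chi'(\xi)|\le2\min(1,\xi^2/L^2)\le2(|\xi|/L)^{1/2}.
\]

\medskip
\noindent\underline{\textbf{Horizontal transport:}} By Lemma \ref{lem:BS}, $|u|_1\lesssim M$ for every $x$. Using \eqref{mult},
\[
|\la uf,(K-1)\p_xf\ra|\lesssim L^{-1/2}\|uf\|_{3/4}\|\p_xf\|_{-1/4}\lesssim ML^{-1/2}\|f\|_{3/4}\|\p_xf\|_{-1/4}.
\]

\medskip
\noindent\underline{\textbf{Vertical transport:}} The symbol $m(\xi)=\xi\chi(\xi)$ satisfies
\[
|m(j)-m(j')|\lesssim L^{-1/2}|j-j'|\big(|j|^{1/2}+|j'|^{1/2}\big).
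\]
By \eqref{comm}, Lemma \ref{lem:BS} and the bound $|f|_0\le2M$,
\[
|\la wf,(K-1)\p_zf\ra|\lesssim L^{-1/2}\int A(w)|f|_0|f|_{1/2}\,dx\lesssim ML^{-1/2}\|\p_xf\|_{-1/4}\|f\|_{1/2}.
\]

\medskip
\noindent\underline{\textbf{Combining the estimates:}} By \eqref{poinc},
\[
2|\la vf,K\nabla f\ra|\le C_1ML^{-1/2}\|\nabla f\|_{-1/4}^2 .
\]
Since $2\alpha<\frac12$, we can fix $L\ge N$ so that $C_1ML^{-1/2}\le\frac12\eps^2L^{-2\alpha}$. Put $\gamma=\frac18\eps^2L^{-2\alpha}$. Using $\la Kf,f\ra\le\|f\|_0^2$ and \eqref{poinc}, we get
\[
d\big(e^{\gamma t}\la Kf,f\ra\big)+2\gamma e^{\gamma t}\|\nabla f\|_{-1/4}^2\,dt\le e^{\gamma t}d\mathcal M .
\]
Let $Y=\int_0^\infty e^{\gamma t}\|\nabla f\|_{-1/4}^2\,dt$. Localization and Fatou's lemma give $2\gamma\,\E Y\le\E\|f(0)\|_0^2\le M^2$, which is the second bound in \eqref{decay}. Since $\|f\|_0$ is nonincreasing,
\[
(e^{\gamma t}-1)\|f(t)\|_0^2\le\gamma\int_0^te^{\gamma t'}\|f\|_0^2\,dt'\le2\gamma Y .
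\]
Together with $\|f(t)\|_0\le M$, this gives the first bound.
\end{proof}

\subsection{Passage to the limit}
Let
\[
\mathcal X=C([0,\infty);H^{-1}(\T^2))\cap L^2_{\rm loc}([0,\infty);L^2(\T^2)),
\]
with the topology of convergence on bounded time intervals. We pass to the limit along two sequences at once, as needed in Section \ref{sec:proof1}.

\begin{proposition}\label{prop:mart}
Let $\nu_i,\nu_i'\to0$. Along a subsequence, $(\omega^{\nu_i},\omega^{\nu_i'})$ converges in law on $\mathcal X\times\mathcal X$ to a pair of global martingale solutions. The two solutions have the same stochastic basis, the same Brownian motions and the same initial value.
\end{proposition}

\begin{proof}
Fix $T$. Since $\|f\|_{H^{3/4}(\T^2)}\lesssim\|f\|_0+\|\nabla f\|_{-1/4}$, the family $\omega^\nu$ is bounded in $L^2(\Omega\times(0,T);H^{3/4})$. By Lemma \ref{lem:BS} and Proposition \ref{prop:unif}, the drift terms in \eqref{app} are bounded in $L^2(\Omega\times(0,T);H^{-2})$. Also $\sum_n\|\dv(\sigma_n\omega^\nu)\|_{H^{-1}}^2\lesssim M^2$. By the Burkholder--Davis--Gundy inequality and Kolmogorov's criterion, $\omega^\nu$ is therefore bounded in $L^2(\Omega;C^{1/4}([0,T];H^{-2}))$. These bounds and the $L^\infty$ bound imply tightness on $\mathcal X$, by the Arzel\`a--Ascoli theorem and interpolation.

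By the theorems of Prokhorov and Skorokhod, we may assume that, on a new probability space, copies of $(\omega^{\nu_i},\omega^{\nu_i'},W)$ converge a.s.\ to a limit $(\omega^1,\omega^2,\tilde W)$. The independence of future Brownian increments from the past is preserved in the limit. Hence $\tilde W$ is a family of Brownian motions for the augmented filtration generated by the limit. The $L^\infty$ bound and \eqref{decay} hold for $\omega^1$ and $\omega^2$ by lower semicontinuity.

We verify \eqref{weak} for $\omega^1$; the argument for $\omega^2$ is the same. By bounded convergence, $\omega^{\nu_i}\to\omega^1$ strongly in $L^2(\Omega\times(0,T)\times\T^2)$. The fields $v[J_{\nu_i}\omega^{\nu_i}]$ are bounded in this space, so they converge weakly to $v[\omega^1]$. Likewise $\nabla\omega^{\nu_i}\rightharpoonup\nabla\omega^1$ in $L^2(\Omega\times(0,T);X^{-1/4})$. Thus the time integrals in the weak form of \eqref{app} converge weakly in $L^1(\Omega\times(0,T))$ to those in \eqref{weak}, and the viscous term tends to zero. The integrands $(\la\sigma_n\omega^{\nu_i},\nabla\varphi\ra)_n$ are uniformly bounded in $\ell^2$ and converge a.s.\ in $L^2(0,T;\ell^2)$. By \cite[Lemma 2.1]{DGT}, the stochastic integrals converge in probability in $L^2(0,T)$, and hence in $L^1(\Omega\times(0,T))$.

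This proves \eqref{weak} for a.e.\ $t$, and then for all $t$ by continuity in $H^{-1}$. Continuity in $X^{-1/4}$ follows from Lemma \ref{lem:ito} with $s=\frac14$ and $F=v[\omega^1]\omega^1$.
\end{proof}

\section{Pathwise Uniqueness}\label{sec:unique}

In this section $K=K_{1/4,N}$, so that $\la Kf,f\ra$ is comparable to $\|f\|_{-1/4}^2$.

\begin{proposition}\label{prop:uniq}
Let $\omega^1$ and $\omega^2$ be solutions with the same stochastic basis and the same $W$. Set $f=\omega^1-\omega^2$, $M(t)=\|\omega^1(t)\|_{L^\infty}+\|\omega^2(t)\|_{L^\infty}$ and
\[
\Theta(t)=C_\eps\int_0^t\big(1+M^{14}+\|\p_x\omega^1\|_{-1/4}^2\big)\,dt' .
\]
If $C_\eps=C(\eps,\alpha,N)$ is large enough, then for every $\delta>0$,
\begin{equation}\label{stab}
\Pb\Big(\sup_{t\ge0}e^{-\Theta(t)}\la Kf(t),f(t)\ra>\delta\ \Big|\ \mathcal F_0\Big)\le\frac{\la Kf(0),f(0)\ra}{\delta}.
\end{equation}
In particular, $\omega^1\equiv\omega^2$ a.s.\ on the event $\{\omega^1(0)=\omega^2(0)\}$.
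\end{proposition}

\begin{proof}
Write $v[\omega^1]=(u^1,w^1)$ and $v[f]=(\tilde u,\tilde w)$, and set
\[
E=\|f\|_{-1/4},\qquad G=\|\nabla f\|_{-3/8}.
\]
We apply Lemma \ref{lem:ito} with $s=\frac14$, $L=N$ and $F=v[\omega^1]f+v[f]\omega^2$. Since $\frac14+\alpha\le\frac38$,
\begin{equation}\label{diff}
d\la Kf,f\ra+\eps^2N^{-2\alpha}G^2\,dt\le2(I_1+I_2+I_3)\,dt+d\mathcal M,
\end{equation}
where
\[
I_1=\la u^1f+\tilde u\,\omega^2,K\p_xf\ra,\qquad I_2=\la\tilde w\,\omega^2,K\p_zf\ra,\qquad I_3=\la w^1f,K\p_zf\ra .
\]
We have $\|f\|_{5/8}\lesssim E+G$. By interpolation,
\begin{equation}\label{interp}
\|f\|_0\le\|f\|_{1/2}\lesssim E^{1/7}(E+G)^{6/7}.
\end{equation}

\medskip
\noindent\underline{\textbf{Estimate of $I_1$:}} Lemma \ref{lem:BS} gives $\|u^1\|_{L^\infty}\lesssim M$ and $\|\tilde u\|_0\lesssim\|f\|_0$. Also $\|K\p_xf\|_0\lesssim\|\p_xf\|_{-1/2}\le G$. Hence $|I_1|\lesssim M\|f\|_0G$.

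\medskip
\noindent\underline{\textbf{Estimate of $I_2$:}} This term carries the loss of a horizontal derivative, and it is the one that the Rayleigh condition cancels in \cite{MW,HL2}. Here Lemma \ref{lem:BS} gives $\|\tilde w\|_0\lesssim G$, while $\|K\p_zf\|_0\lesssim\|f\|_{1/2}$. Hence $|I_2|\lesssim M\|f\|_{1/2}G$.

\medskip
\noindent\underline{\textbf{Estimate of $I_3$:}} The symbol $m(\xi)=\xi(1+\xi^2/N^2)^{-1/4}$ satisfies $|m'(\xi)|\lesssim\la\xi\ra^{-1/2}$. Therefore
\[
|m(j)-m(j')|\lesssim|j-j'|\max(\la j\ra,\la j'\ra)^{-1/2}\le|j-j'|\la j\ra^{-1/4}\la j'\ra^{-1/4}.
\]
By \eqref{comm} and Lemma \ref{lem:BS},
\[
|I_3|\lesssim\int A(w^1)|f|_{-1/4}^2\,dx\lesssim\|\p_x\omega^1\|_{-1/4}\,E\,\sup_x|f|_{-1/4}.
\]
The fundamental theorem of calculus in $x$ gives
\[
\sup_x|f|_{-1/4}^2\lesssim E^2+\|\p_xf\|_{-3/8}\|f\|_{-1/8}\lesssim(E+G)^2 .
\]

\medskip
\noindent\underline{\textbf{Combining the estimates:}} By \eqref{interp} and Young's inequality,
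\begin{align*}
2(I_1+I_2+I_3)&\le CME^{1/7}(E+G)^{13/7}+C\|\p_x\omega^1\|_{-1/4}E(E+G)\\
&\le\eps^2N^{-2\alpha}G^2+\Theta'(t)\la Kf,f\ra,
\end{align*}
provided $C_\eps$ is large enough. The process $\Theta$ is adapted and continuous, and it is finite by Definition \ref{def:sol}. Thus \eqref{diff} shows that $e^{-\Theta}\la Kf,f\ra$ is a nonnegative continuous local supermartingale. The maximal inequality gives \eqref{stab}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof1}

\subsection{Step 1: Data with a deterministic bound}
Suppose that $\|\omega_0\|_{L^\infty}\le M$ a.s. We use the criterion of Gy\"ongy and Krylov \cite[Lemma 1.1]{GK}. It states that a sequence of random variables in a Polish space converges in probability if every pair of subsequences has a further subsequence whose joint laws converge to a measure carried by the diagonal. Propositions \ref{prop:mart} and \ref{prop:uniq} verify this condition. Hence, as $\nu\to0$, $\omega^\nu$ converges in probability in $\mathcal X$ to an adapted process $\omega$ on the original basis.

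The passage to the limit in Proposition \ref{prop:mart}, now with $W$ fixed, shows that $\omega$ is a global pathwise solution. The bounds \eqref{decay} and $\|\omega(t)\|_{L^\infty}\le\|\omega_0\|_{L^\infty}$ follow by lower semicontinuity along an a.s.\ convergent subsequence. Since $\p_xu=-\p_zw$, Lemma \ref{lem:BS} and \eqref{decay} give $\p_xu,w\in L^2((0,\infty)\times\D)$ a.s. This proves (iii), and the existence statement in (i) for such data.

\subsection{Step 2: General data by localization}
For $i\ge1$, let $\Omega_i=\{i-1\le\|\omega_0\|_{L^\infty}<i\}\in\mathcal F_0$. Let $\omega_i$ be the solution from Step 1 with datum $\mathbf 1_{\Omega_i}\omega_0$. Multiplication by $\mathbf 1_{\Omega_i}$ commutes with stochastic integration. Hence $\omega=\sum_i\mathbf 1_{\Omega_i}\omega_i$ is a global pathwise solution with the properties in (i). It is unique by Proposition \ref{prop:uniq}.

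\subsection{Step 3: Continuous dependence}
Apply \eqref{stab} to $\omega^1=\omega$ and $\omega^2=\omega^i$. By the $L^\infty$ bound in (i), $\Theta(T)$ is dominated by an a.s.\ finite random variable which does not depend on $i$. This proves (ii). \qed

\section{Proof of Theorem \ref{thm:limit}}\label{sec:proof2}

We use a relative entropy of the type introduced by Brenier \cite{Bre03}. Constants in this section may depend on $\omega^*$ and $T$, but not on $\eps$ or $\nu$.

\subsection{Step 1: The entropy}
Extend $\omega^*$ to a $C^2$ function on $[0,T]\times\T\times\R$ with $\p_z\omega^*\ge\kappa/2$, which for large $|z|$ is an affine function of $z$ alone. Let $Z(t,x,\cdot)$ be the inverse of $\omega^*(t,x,\cdot)$. Then $Z$ has bounded first and second derivatives, and $\p_aZ\ge c>0$. For $z\in[0,\pi]$ define
\[
\eta(t,x,z,a)=\int_{\omega^*(t,x,z)}^a\big(Z(t,x,a')-z\big)\,da',
\]
and extend $\eta$ evenly in $z$. This function is convex in $a$ and comparable to $(a-\omega^*)^2$. Since $Z(t,x,\omega^*)=z$, we have on $\D$
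\[
\p_t\eta=\int_{\omega^*}^a\p_tZ\,da',\quad\p_x\eta=\int_{\omega^*}^a\p_xZ\,da',\quad\p_z\eta=\omega^*-a,\quad\nabla\p_a\eta=(\p_xZ,-1).
\]
Let $v^*=(u^*,w^*)=v[\omega^*]$. Applying $\p_t+v^*\cdot\nabla$ to the identity $Z(t,x,\omega^*)=z$ gives
\begin{equation}\label{Zeq}
(\p_tZ+u^*\p_xZ)\big|_{a=\omega^*}=w^* .
\end{equation}

Let $\omega^\nu$ solve \eqref{app} with datum $\omega^*(0)$. Set $f=\omega^\nu-\omega^*$, $v=(u,w)=v[J_\nu\omega^\nu]$ and $\mathcal H=\int_\D\eta(t,x,z,\omega^\nu)$. By \eqref{ito-eta},
\[
d\mathcal H\le(R_1+R_2)\,dt+d\mathcal M,
\]
where
\begin{align*}
R_1&=\int_\D(\p_t\eta+u\p_x\eta+w\p_z\eta),\\
R_2&=-\int_\D\Big(\nu+\frac{\eps^2}2q_1\Big)\p_x\omega^\nu\,(\p_xZ)(\omega^\nu)+\int_\D\Big(\nu+\frac{\eps^2}2q_2\Big)\p_z\omega^\nu .
\end{align*}
Since $|\nabla\eta|\lesssim|f|$, the quadratic variation of $\mathcal M$ is at most $C\eps^2\int_0^t\mathcal H\,dt'$.

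\subsection{Step 2: The transport terms}
Recall that $u$ is bounded. By Taylor's formula and \eqref{Zeq},
\[
R_1=\int_\D(u-u^*)(\p_xZ)(\omega^*)f-\int_\D(w-w^*)f+O(\|f\|_0^2).
\]
We have $v-v^*=J_\nu v[f]+(J_\nu-1)v^*$, and the last term is $O(\sqrt\nu)$ because $v^*\in C^1$. The horizontal component of $J_\nu v[f]$ is $O(\|f\|_0)$ in $L^2$. The vertical component does not contribute. Indeed, if $\psi$ is the stream function of $f$, then
\[
\int_\D J_\nu\p_x\psi\,\p_z^2\psi=-\int_\D J_\nu\p_x\p_z\psi\,\p_z\psi=0 .
\]
Hence $R_1\lesssim\mathcal H+\nu$.

\subsection{Step 3: The It\^o correction}
We claim that $q_2'=\sum_llb_l\sin2lz$ belongs to $L^1$. Differentiating the formula for $b_l$ with respect to $l$ shows that $lb_l=O(l^{-2\alpha})$ has increments $O(l^{-1-2\alpha})$. Apply the elementary inequality
\[
\Big\|\sum_lm_le^{ilz}\Big\|_{L^1}^2\lesssim\|m\|_{\ell^2}\,\|m_{\cdot+1}-m\|_{\ell^2}
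\]
to the pieces of a smooth dyadic decomposition of $(lb_l)$. The piece with $l\sim2^i$ has $L^1$ norm $O(2^{-2\alpha i})$, which proves the claim.

Since $q_1$ does not depend on $x$ and $q_2$ vanishes on the walls, integration by parts gives
\[
R_2=\int_\D\Big(\nu+\frac{\eps^2}2q_1\Big)\int_0^{\omega^\nu}\p_x^2Z\,da'+\nu\int_\D\p_z\omega^\nu-\frac{\eps^2}2\int_\D q_2'\,\omega^\nu .
\]
By the $L^\infty$ bound on $\omega^\nu$, we obtain $|R_2|\lesssim\nu+\eps^2$.

Since $\mathcal H(0)=0$, the Burkholder--Davis--Gundy and Young inequalities yield
\[
\E\sup_{t'\le t}\mathcal H\lesssim\eps^2+\nu+\int_0^t\E\,\mathcal H\,dt' .
\]
Gr\"onwall's lemma gives $\E\sup_{t\le T}\|\omega^\nu-\omega^*\|_0^2\lesssim\eps^2+\nu$. Finally, $\omega^\nu\to\omega^\eps$ in probability in $\mathcal X$ as $\nu\to0$, and the theorem follows by lower semicontinuity. \qed

\section{Concluding Remarks}

An arbitrarily weak Kraichnan noise turns the 2D hydrostatic Euler equations into a globally well-posed problem in the class of bounded vorticity. The solutions follow the deterministic convex solutions on their lifespan, continue beyond it, and relax to a Couette flow. They are not claimed to be smooth. In fact, \eqref{SHE} formally conserves $\|\omega-\bar\omega_0\|_{L^2}$, whereas \eqref{decay} shows that this quantity is entirely dissipated.

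The result requires a rough noise. We have not optimized $\alpha_0$, whose value is dictated by Lemma \ref{lem:coer}, and we do not know how regular the noise can be. The proof also relies on the maximum principle for $\omega$. This principle is lost in three dimensions and in the presence of buoyancy, so those cases are not covered.

\end{document}
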